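\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{satz}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{koro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newcommand{\heading}[1]{\par\vspace{0.9cm}\refstepcounter{section}
\centerline{\large\bf\thesection. #1}\nopagebreak\vspace{0.5cm}}
\newcommand{\ci}[1]{\textbf{\cite{#1}}}
\newcommand{\qed}{\hfill$\blacksquare$\par\vspace{0.3cm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}^n}
\newcommand{\MVal}{\mathbf{MVal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\e}{\bar{e}}
\begin{document}

\begin{center}
{\Large\bf Monotone Minkowski Valuations\\[0.2cm] and Their Differences}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize {\bf Abstract.} The monotone, translation invariant, and rotation equivariant Minkowski valuations are classified in terms of mixed volumes with rotating bodies of revolution. Every continuous Minkowski valuation with these invariance properties is shown to be a difference of two monotone ones. This determines the exact regularity of generating functions. Two problems of Schuster and Wannerer, on spherical Crofton measures and on the Alesker--Fourier transform, are settled in all degrees.
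\end{quote}

\heading{Introduction}

A map $\Phi$ from the space $\K$ of convex bodies in $\R^n$ to itself is a \emph{Minkowski valuation} if
\[\Phi(K\cup L)+\Phi(K\cap L)=\Phi K+\Phi L\]
for all $K,L\in\K$ with convex union. Ludwig \ci{Lud02,Lud05} discovered that compatibility with the special linear group singles out a few classical operators. In contrast, the continuous Minkowski valuations which are translation invariant and $\mathrm{SO}(n)$ equivariant form an infinite dimensional cone. The search for an analogue of Hadwiger's theorem for this cone began with work of Schneider \ci{Sch74} and Kiderlen \ci{Kid} in degree one, and of Schuster \ci{Schu07,Schu10} in higher degrees.

Schuster and Wannerer \ci{SW15} proved that the smooth, even, homogeneous members of the cone are convolutions of an area measure with a \emph{generating function}. They later removed these three assumptions at the cost of allowing generating measures \ci{SW18}. Regularity of these measures was then obtained by Dorrek \ci{Dor}, by Brauner and Ortega-Moreno \ci{BO}, and through the description of all zonal real valued valuations by Knoerr \ci{Kno} and by Brauner, Hofst\"atter, and Ortega-Moreno \ci{BHO}. For Minkowski valuations, all these results give necessary conditions only. Conditions which are also sufficient were found for weakly monotone valuations of degree one \ci{Kid} and for even valuations of degree $n-1$ \ci{Schu07}.

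In this article we classify the \emph{monotone} members of the cone, with no assumption on smoothness, parity, or homogeneity. We also prove that every member of the cone is a difference of two monotone ones. The resulting integral representation is optimal, in that the functions it allows are exactly the differences of generating functions. The proofs have two main ingredients. One is a convexity property of mixed volumes under rotations of bodies of revolution. The other is an a priori estimate obtained by induction on the dimension.

In the last section we return to even valuations. There we decide, for each degree, the questions from \ci{SW15} whether a natural necessary condition characterizes spherical Crofton measures, and whether the Alesker--Fourier transform acts on Minkowski valuations.

\heading{Statement of principal results}

Unless stated otherwise, $n\geq3$. Measures are finite signed Borel measures. We write $h(K,\cdot)=h_K$ for the support function of $K\in\K$, $S_i(K,\cdot)$ for its area measures, $V_i(K)$ for its intrinsic volumes, and $V(K_1,\dots,K_n)$ for the mixed volume. The symbol $K[i]$ stands for $i$ copies of $K$, and $B$ is the unit ball. We fix a pole $\e\in S^{n-1}$ and call a function or measure \emph{zonal} if it is invariant under all orthogonal maps fixing $\e$. A measure is \emph{centered} if it annihilates linear functions.

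Let $\MVal$ be the cone of continuous, translation invariant, $\mathrm{SO}(n)$ equivariant Minkowski valuations, and let $\MVal_i$ consist of those which are homogeneous of degree $i$. We call $\Phi$ \emph{monotone} if $K\subseteq K'$ implies $\Phi K\subseteq\Phi K'$, and \emph{even} if $\Phi(-K)=\Phi K$. The radius of the ball $\Phi B$ is denoted by $r(\Phi)$. Our starting point is the following extension of the main result of \ci{SW15}.

\begin{satz}[\cite{SW18}]\label{known}
For every $\Phi\in\MVal$ there are unique $c_0,c_n\geq0$ and unique centered zonal measures $\mu_1,\dots,\mu_{n-1}$ on $S^{n-1}$ such that
\[h(\Phi K,\cdot)=c_0+\sum_{i=1}^{n-1}S_i(K,\cdot)\ast\mu_i+c_nV_n(K),\qquad K\in\K.\]
\end{satz}

A converse requires a supply of support functions. By a \emph{body of revolution} we mean a body $L\in\K$, of any dimension, with zonal support function. For $u\in S^{n-1}$ we put $L(u)=\vartheta L$, where $\vartheta$ is any rotation with $\vartheta\e=u$.

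\begin{satz}\label{convex}
Let $1\leq i\leq n-1$, let $K_1,\dots,K_i\in\K$, and let $L_1,\dots,L_{n-i}$ be bodies of revolution. Then
\[u\mapsto V(K_1,\dots,K_i,L_1(u),\dots,L_{n-i}(u)),\qquad u\in S^{n-1},\]
is the support function of a convex body.
\end{satz}

Let $D=B\cap\e^\perp$. Theorem \ref{convex} permits the following definition.

\vspace{0.3cm}
\noindent{\bf Definition} \emph{For $1\leq i\leq n-1$ and a body of revolution $L$, the monotone Minkowski valuation $\Psi_{i,L}\in\MVal_i$ is given by}
\[h(\Psi_{i,L}K,u)=V(K[i],L(u),D(u)[n-i-1]),\qquad u\in S^{n-1}.\]

Our main result describes all of $\MVal$ in terms of these maps.

\begin{satz}\label{main}
{\rm(i)} A map $\Phi:\K\to\K$ is a monotone, translation invariant, and $\mathrm{SO}(n)$ equivariant Minkowski valuation if and only if there are $c_0,c_n\geq0$ and bodies of revolution $L_1,\dots,L_{n-1}$ such that
\[\Phi K=c_0B+\sum_{i=1}^{n-1}\Psi_{i,L_i}K+c_nV_n(K)B,\qquad K\in\K.\]
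The constants are unique, and the bodies are unique up to translation.

\vspace{0.1cm}
\noindent{\rm(ii)} For every $\Phi\in\MVal$ there are $c_0,c_n\geq0$ and bodies of revolution $L_i^\pm\subseteq C_n\,r(\Phi)B$, where $C_n$ depends only on $n$, such that
\[\Phi K+\sum_{i=1}^{n-1}\Psi_{i,L_i^-}K=c_0B+\sum_{i=1}^{n-1}\Psi_{i,L_i^+}K+c_nV_n(K)B,\qquad K\in\K.\]
The differences $h(L_i^+,\cdot)-h(L_i^-,\cdot)$ are unique up to linear functions.
\end{satz}

For valuations of degree one, (i) follows from \ci{Kid} and (ii) from \ci{Dor}. In degree $n-1$, (i) follows from \ci{McM90,Schu07}. By (i), a monotone element of $\MVal$ is a sum of homogeneous Minkowski valuations. This is false without monotonicity \ci{Dor}.

We next express Theorem \ref{main} through generating functions. For a function $g$ of one variable we write $\breve g(v)=g(\e\cdot v)$, on a sphere of any dimension. On $S^m$ we use the operator $\Box_{m+1}=\frac1m\Delta_S+1$, where $\Delta_S$ is the spherical Laplacian. Let $\mathcal G_m$ be the space of locally Lipschitz functions $g$ on $(-1,1)$ for which
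\[(1-t^2)^{m/2}g'(t)\]
agrees almost everywhere with a function of bounded variation on $(-1,1)$. Functions in $\mathcal G_1$ are extended continuously to $[-1,1]$.

\begin{satz}\label{gen}
For every $\Phi\in\MVal$ there are $c_0,c_n\geq0$ and functions $g_i\in\mathcal G_{n-i}$, unique up to linear functions, such that
\begin{equation}\label{rep}
h(\Phi K,u)=c_0+\sum_{i=1}^{n-1}\int_{S^{n-1}}g_i(u\cdot v)\,dS_i(K,v)+c_nV_n(K)
\end{equation}
for all $K\in\K$ and all $u\in S^{n-1}$, with absolutely convergent integrals. Moreover:
\begin{enumerate}
\item[(i)] Given $c_0,c_n\geq0$ and $g_i\in\mathcal G_{n-i}$, formula (\ref{rep}) defines a monotone Minkowski valuation if and only if $\Box_{n-i+1}\breve g_i$ is a non-negative measure on $S^{n-i}$ for every $i$.
\item[(ii)] Every function in $\mathcal G_{n-i}$ is the difference of the generating functions of two elements of $\MVal_i$.
\end{enumerate}
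\end{satz}

For $\Phi\in\MVal_i$ it was known that $\Box_n\breve g_i$ is a measure on $S^{n-1}$ \ci{Dor,BO}, which means that $g_i\in\mathcal G_{n-1}$. Theorem \ref{gen} lowers the index from $n-1$ to $n-i$, and by (ii) no smaller linear space will do.

Finally, recall from \ci{Schu10,SW15} that an $\mathrm O(i)\times\mathrm O(n-i)$ invariant measure $\mu$ on $S^{n-1}$ is the \emph{spherical Crofton measure} of an even $\Phi\in\MVal_i$ if $h(\Phi K,\cdot)=\mathrm{vol}_i(K|\,\cdot\,)\ast\mu$ for all $K$. Its cosine transform $\int|u\cdot v|\,d\mu(v)$ is then a support function. Schuster and Wannerer \ci{SW15} asked whether this condition is sufficient. They also asked whether the Alesker--Fourier transform of a smooth even Minkowski valuation is again a Minkowski valuation (see Section 6).

\begin{satz}\label{even}
Let $1\leq i\leq n-1$.
\begin{enumerate}
\item[(i)] If $i\leq n-2$, there is a smooth $\mathrm O(i)\times\mathrm O(n-i)$ invariant measure whose cosine transform is a support function, but which is not the spherical Crofton measure of any element of $\MVal_i$.
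\item[(ii)] The Alesker--Fourier transform maps all smooth even elements of $\MVal_i$ into $\MVal_{n-i}$ if and only if $i=1$.
\end{enumerate}
\end{satz}

For $i=n-1$ there is no measure as in (i) \ci{Schu07}. The case $i=1$ of (i) is due to Dorrek \ci{Dor}, and it implies the case $i=n-1$ of (ii).

Our results determine the monotone part of $\MVal_i$ and the linear span of $\MVal_i$. For $i=n-1$ we also describe the whole cone (Proposition \ref{top}). For $i\leq n-2$ we do not decide which non-monotone elements of the span are Minkowski valuations.

\heading{Zonal functions and bodies of revolution}

Here we collect background material and prove three lemmas which relate generating functions to bodies of revolution. Our general reference is \ci{Sch14}. We write $\kappa_d$ for the volume of the $d$-dimensional unit ball, $\|\nu\|$ for the total variation of a measure, and $\|\cdot\|_1$ for the norm of $L^1(0,\pi)$.

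The convolution of a measure $\sigma$ with a zonal function is $(\sigma\ast\breve g)(u)=\int g(u\cdot v)\,d\sigma(v)$. It extends to zonal measures, is associative, and commutes with $\Delta_S$. We regularize with the kernels $\eta_l(t)=a_l(1+t)^l$, normalized so that $\breve\eta_l$ has integral one on the sphere in question. If $\sigma$ is zonal, then $\sigma\ast\breve\eta_l=\breve g$ for a polynomial $g$. As $l\to\infty$, regularizations converge uniformly for continuous functions, in $L^1$ for integrable functions, and weakly for measures. Since $\eta_l\geq0$, the regularization of a support function is a support function \ci{Kid}.

A smooth function $h$ on the sphere is a support function if and only if $\nabla_S^2h+h\,\mathrm{Id}\geq0$. For $h(u)=g(u\cdot v)$, the value of this form at $u$ on a unit vector $w\perp u$ is
\begin{equation}\label{hess}
g(t)-tg'(t)+g''(t)(w\cdot v)^2,\qquad t=u\cdot v.
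\end{equation}
On $S^m$, the operator $m\Box_{m+1}$ therefore acts on zonal functions by
\[\mathcal D_mg=(1-t^2)g''+m(g-tg').\]

The \emph{axial image} of a measure on a sphere is its image on $[-1,1]$ under $v\mapsto\e\cdot v$. A zonal measure is determined by its axial image. The \emph{meridian} of a body of revolution $L$ is its section with a two-dimensional subspace containing $\e$. We denote by $\nu_L$ the axial image of the length measure of the meridian. By Minkowski's theorem in the plane, $L\mapsto\nu_L$ is an additive bijection from translation classes of bodies of revolution onto centered non-negative measures on $[-1,1]$. It is weakly continuous, and $L\subseteq\|\nu_L\|B$ if $o\in L$.

For $f\in C([-1,1])$ put $T_0f=f$ and, for $k\geq1$,
\[(T_kf)(s)=(1-s^2)^{k/2}f(s)+ks\int_0^sf(t)(1-t^2)^{(k-2)/2}\,dt.\]
Note that $T_k$ fixes the function $f(t)=t$. For $0<\alpha<\frac\pi2<\beta<\pi$, let $Z_{\alpha,\beta}$ be the convex hull of $D$ and the points $(\tan\alpha)\e$ and $(\tan\beta)\e$. We need three known facts about mixed area measures.

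\begin{prop}\label{disk}
Let $n\geq2$ and $1\leq i\leq n-1$.
\begin{enumerate}
\item[(i)] For $f\in C([-1,1])$ and $K\in\K$,
\[\int f(\e\cdot v)\,dS_i(K,v)=\int(T_{n-i-1}f)(\e\cdot v)\,dS(K[i],D[n-i-1],v).\]
\item[(ii)] For a body of revolution $L$, the axial image of $S(L,D[n-2],\cdot)$ is $\frac12\kappa_{n-1}\nu_L$.
\item[(iii)] The axial image of $S(Z_{\alpha,\beta}[i],D[n-i-1],\cdot)$ is
\[\kappa_{n-1}\left(\frac{\delta_{\cos\alpha}}{|\cos\alpha|}+\frac{\delta_{\cos\beta}}{|\cos\beta|}\right).\]
\end{enumerate}
\end{prop}

For $n=2$ all three statements are immediate. For $n\geq3$, (i) is Corollary 3.11 of \ci{BHO}, and (ii) is the two-dimensional case of the Kubota type formula of Hug, Mussnig, and Ulivelli \ci{HMU} (see also Theorem 5.1 of \ci{BHO}). Statement (iii) follows by the valuation property from the formula for single cones in Section 2.1 of \ci{BHO}.

Let $\nu$ be a centered measure on $[-1,1]$. Its positive and negative parts have the same first moment. Adding to both the same suitable point mass at $1$ or $-1$, we obtain
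\begin{equation}\label{split}
\nu=\nu_{L^+}-\nu_{L^-}\qquad\mbox{with}\qquad L^\pm\subseteq\|\nu\|B.
\end{equation}
For $1\leq i\leq n-1$ and $m=n-i$ we define
\[\varphi_{i,\nu}(K,u)=V(K[i],L^+(u),D(u)[m-1])-V(K[i],L^-(u),D(u)[m-1]).\]
This does not depend on how $\nu$ is written as $\nu_{L^+}-\nu_{L^-}$, and it is linear in $\nu$.

\begin{lem}\label{basic}
{\rm(i)} If $\nu_l\to\nu$ weakly and $\|\nu_l\|$ is bounded, then $\varphi_{i,\nu_l}(K,\cdot)\to\varphi_{i,\nu}(K,\cdot)$ uniformly for each $K$.

\noindent{\rm(ii)} The valuation $\varphi_{i,\nu}(\cdot,\e)$ determines $\nu$. It is monotone if and only if $\nu\geq0$.
\end{lem}

\noindent{\it Proof.} Choose $L_l^\pm$ for $\nu_l$ as in (\ref{split}). Every subsequence has a further subsequence along which these bodies converge, and the limits $L^\pm$ satisfy $\nu=\nu_{L^+}-\nu_{L^-}$. Thus (i) follows from the continuity of mixed volumes.

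Let $\sigma$ be the zonal measure with axial image $\frac12\kappa_{n-1}\nu$. By Proposition \ref{disk} (ii),
\[\left.\frac{d}{d\varepsilon}\right|_{0^+}\varphi_{i,\nu}(D+\varepsilon K,\e)=\frac in\int_{S^{n-1}}h_K\,d\sigma.\]
Since every smooth function is a difference of support functions, this determines $\sigma$. If $\varphi_{i,\nu}(\cdot,\e)$ is monotone, then the left side is monotone in $K$. Hence $\int f\,d\sigma\geq0$ for all smooth $f\geq0$, and $\nu\geq0$. The converse is the monotonicity of mixed volumes. \qed

For a polynomial $g$, $m\geq1$, and $\theta\in[0,\pi]$, put
\[(N_mg)(\theta)=\sin^{m-1}\theta\,(\mathcal D_mg)(\cos\theta),\qquad(A_mg)(\theta)=\sin^m\theta\,(g-tg')(\cos\theta).\]
Differentiation gives $(A_mg)'=\cos\theta\,N_mg$. As $A_mg$ vanishes at $0$ and $\pi$,
\begin{equation}\label{AN}
\int_0^\pi(N_mg)(\theta)\cos\theta\,d\theta=0\qquad\mbox{and}\qquad|A_mg|\leq\|N_mg\|_1.
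\end{equation}

\begin{lem}\label{poly}
Let $g$ be a polynomial, $m=n-i$, and let $\nu$ be the image of $2n(N_mg)(\theta)\,d\theta$ under $\cos:[0,\pi]\to[-1,1]$. Then $S_i(K,\cdot)\ast\breve g=\varphi_{i,\nu}(K,\cdot)$ for all $K\in\K$.
\end{lem}

\noindent{\it Proof.} By (\ref{AN}), $\nu$ is centered. Let $G=T_{m-1}g$ and $\gamma(\theta)=G(\cos\theta)$. From the definition of $T_{m-1}$ we get $G-tG'=(1-t^2)^{(m-1)/2}(g-tg')$, that is,
\[\gamma\sin\theta+\gamma'\cos\theta=A_mg\qquad\mbox{on }(0,\pi).\]
Consequently, $\gamma'$ tends to zero at $0$ and $\pi$, and $\gamma''+\gamma=N_mg$ on $(0,\pi)$. The last equation therefore holds in the sense of distributions on the whole circle, with $N_mg$ extended evenly. The length measure of a planar body with support function $h$ is $h''+h$. Hence, for $L^\pm$ as in (\ref{split}), the function $n\breve G-h_{L^+}+h_{L^-}$ is linear. Proposition \ref{disk} (i) now gives the assertion at $u=\e$, and rotating gives it at every $u$. \qed

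\begin{lem}\label{volterra}
Let $k\geq0$ and $f\in C([-1,1])$. Put $R(\theta)=\sin^k\theta\,f(\cos\theta)$ and $P(\theta)=(T_kf)(\cos\theta)$. Then
\begin{equation}\label{PR}
P(\theta)=R(\theta)+k\cos\theta\int_\theta^{\pi/2}\frac{R(\tau)}{\sin\tau}\,d\tau,\qquad 0<\theta<\pi.
\end{equation}
Moreover, $\int_0^\pi P=(k+1)\int_0^\pi R$ and $\|R\|_1\leq2\|P\|_1$.
\end{lem}

\noindent{\it Proof.} The substitution $t=\cos\tau$ gives (\ref{PR}). Fubini's theorem on $(0,\frac\pi2)$ and on $(\frac\pi2,\pi)$ then gives the integral of $P$. If $I(\theta)$ is the integral in (\ref{PR}), then $(I\sin^{-k}\theta)'=-P\sin^{-k-1}\theta$. Thus
\[R(\theta)=P(\theta)-k\cos\theta\,\sin^k\theta\int_\theta^{\pi/2}\frac{P(\tau)}{\sin^{k+1}\tau}\,d\tau.\]
By Fubini's theorem again, the last term has norm at most $\frac k{k+1}\|P\|_1$. \qed

\heading{Mixed volumes of rotating bodies}

In this section we prove Theorem \ref{convex}. We compute the second variation of the volume of a Minkowski sum when one summand rotates, and arrange the result so that its non-negativity survives polarization.

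Write $v=(z,v')\in\R^2\times\R^{n-2}$ and let $\mathrm O(n-2)$ act on $v'$. Put $\pi'v=(0,v')$, $Jv=(-v_2,v_1,0)$, and $\vartheta_\theta=e^{\theta J}$. Let $K$ and $L$ be of class $C^\infty_+$, and suppose that $L$ is $\mathrm O(n-2)$ invariant. For $v\in S^{n-1}$ with $v'\neq0$, let $Q_K$, $Q_L$, and $Q_0$ be the Hessians at $v$ of the one-homogeneous convex functions $h_K$, $h_L$, and $|v'|$. We regard them as positive semidefinite operators on $v^\perp$. With $\omega=\pi'v/|v'|$, the invariance and convexity of $h_L$ imply
\[\pi'\nabla h_L(v)=\varrho_L(v)\,\omega,\qquad\mbox{where }\varrho_L(v)\geq0.\]

\begin{prop}\label{second}
The function $f(\theta)=V_n(K+\vartheta_\theta L)$ satisfies
\[f''(0)+f(0)=V_n(K)+I_1+I_2+I_3,\]
where, with $w=Jv\in v^\perp$,
\begin{align*}
I_1&=\int_{S^{n-1}}\det\begin{pmatrix}w^{\mathsf T}Q_Lw&-w^{\mathsf T}Q_L\\-Q_Lw&Q_K+Q_L\end{pmatrix}dv,\\
I_2&=\int_0^1\int_{S^{n-1}}\varrho_L\,|v'|\det(Q_K+s\varrho_LQ_0)\,dv\,ds,\\
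I_3&=\int_{\R^2}\int_{|v'|\leq1}\det\nabla_z^2h_L(z,\omega_0)\,\det\nabla_{v'}^2h_{K+L}(z,v')\,dv'\,dz,
\end{align*}
and $\omega_0$ is any unit vector in $\R^{n-2}$.
\end{prop}

\noindent{\it Proof.} For a smooth map $X:S^{n-1}\to\R^n$ consider the signed volume
\[\Vol(X)=\int_{S^{n-1}}X_1\,dX_2\wedge\dots\wedge dX_n.\]
By Stokes' theorem it is an alternating multilinear function of $X_1,\dots,X_n$, and $\Vol(\nabla h_K)=V_n(K)$. For a smooth family of maps it follows that
\begin{equation}\label{first}
\frac d{ds}\Vol(X)=\int_{S^{n-1}}\det\big(\partial_sX,dX(b_1),\dots,dX(b_{n-1})\big)\,dv,
\end{equation}
where $v,b_1,\dots,b_{n-1}$ is a positively oriented orthonormal basis.

Let $x=\nabla h_K$, $y=\nabla h_L$, and
\[W(\theta,\tau)=\Vol(x+\vartheta_\theta\circ y\circ\vartheta_{-\tau}).\]
Then $f(\theta)=W(\theta,\theta)$. If we compute $W_\tau(\theta,\theta)$ by (\ref{first}), all $n$ columns lie in $v^\perp$. So $W_\tau(\theta,\theta)=0$, whence $f'(\theta)=W_\theta(\theta,\theta)$ and
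\begin{equation}\label{fW}
f''(0)+f(0)=W_{\theta\tau}(0,0)+(W_{\theta\theta}+W)(0,0).
\end{equation}
By (\ref{first}),
\[W_\tau(\theta,0)=\int_{S^{n-1}}\det\big(-\vartheta_\theta Q_Lw,\,(Q_K+\vartheta_\theta Q_L)b_1,\dots,(Q_K+\vartheta_\theta Q_L)b_{n-1}\big)\,dv.\]
Express the columns in the basis $v,b_1,\dots,b_{n-1}$. The first row vanishes at $\theta=0$, so only this row has to be differentiated. Since $v\cdot J\xi=-w\cdot\xi$ for all $\xi$, we obtain $W_{\theta\tau}(0,0)=I_1$.

The first two components of $x+\vartheta_\theta y$ are
\[x_1+y_1\cos\theta-y_2\sin\theta\qquad\mbox{and}\qquad x_2+y_1\sin\theta+y_2\cos\theta,\]
and the others do not depend on $\theta$. As $\Vol$ is alternating and multilinear,
\[W(\theta,0)=\Vol(x+\pi'y)+\Vol(y+\pi'x)+a\cos\theta+b\sin\theta\]
with constants $a,b$. Thus the last term in (\ref{fW}) equals $\Vol(x+\pi'y)+\Vol(y+\pi'x)$.

Apply (\ref{first}) to $X=x+s\pi'y$. Off the null set $\{v'=0\}$ we have $\partial_sX=\varrho_L\omega$ and
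\[dX(b_j)=(Q_K+s\varrho_LQ_0)b_j+s\,d\varrho_L(b_j)\,\omega.\]
The last summand is parallel to the first column and can be dropped. Since $\omega\cdot v=|v'|$, integration over $s$ gives $\Vol(x+\pi'y)=V_n(K)+I_2$.

Finally, let $Y=y+\pi'x$. A cyclic permutation of the first three components gives
\[\Vol(Y)=\int_{S^{n-1}}dY_1\wedge dY_2\wedge(Y_3\,dY_4\wedge\dots\wedge dY_n).\]
The map $Y$ is homogeneous of degree zero. By radial projection we may therefore integrate over the boundary $\R^2\times S^{n-3}$ of the cylinder $\{|v'|\leq1\}$ instead. There $(Y_1,Y_2)=\nabla_zh_L(z,\omega_0)$ depends on $z$ alone, so
\[dY_1\wedge dY_2=\det\nabla_z^2h_L(z,\omega_0)\,dz_1\wedge dz_2.\]
Moreover, $(Y_3,\dots,Y_n)=\nabla_{v'}h_{K+L}$. For fixed $z\neq0$, Stokes' theorem (for $n=3$, the fundamental theorem of calculus) yields
\[\int_{S^{n-3}}Y_3\,dY_4\wedge\dots\wedge dY_n=\int_{|v'|\leq1}\det\nabla_{v'}^2h_{K+L}(z,v')\,dv'.\]
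Hence $\Vol(Y)=I_3$ by Fubini's theorem. \qed

\noindent{\it Proof of Theorem \ref{convex}.} Regularizing and adding a small ball, we may assume that all bodies are of class $C^\infty_+$. The function in question is then smooth, and we must show that its restriction $\phi$ to any great circle satisfies $\phi''+\phi\geq0$. Choose coordinates in which the circle is $\theta\mapsto\vartheta_\theta e_1$ and the point considered is $\theta=0$. The bodies $L_b(e_1)$ are $\mathrm O(n-2)$ invariant, and $L_b(\vartheta_\theta e_1)=\vartheta_\theta L_b(e_1)$.

Apply Proposition \ref{second} to $K=\sum s_aK_a$ and $L=\sum t_bL_b(e_1)$ with $s_a,t_b>0$. Then $f''(0)+f(0)$ is a polynomial in these variables, and the coefficient of $s_1\cdots s_it_1\cdots t_{n-i}$ is $n!\,(\phi''(0)+\phi(0))$. We claim that all its coefficients are non-negative.

This is clear for the term $V_n(K)$. For the integrals, recall that if $M_j$ are positive semidefinite matrices, then $\det(\sum\lambda_jM_j)$ has non-negative coefficients, namely multiples of mixed discriminants. The matrix in $I_1$ belongs to the quadratic form
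\[(c,\xi)\mapsto\xi\cdot Q_K\xi+(\xi-cw)\cdot Q_L(\xi-cw)\]
on $\R\times v^\perp$. It is therefore a linear combination of positive semidefinite matrices with coefficients $s_a,t_b$. The same holds for both matrices in $I_3$. It holds for the matrix in $I_2$ as well, because $\varrho_L=\sum t_b\varrho_{L_b(e_1)}$ has non-negative coefficients. So all three integrands are polynomials with non-negative coefficient functions. These functions are integrable since $I_1,I_2,I_3$ are finite, and the claim follows. \qed

\heading{Proof of the main results}

We begin with the a priori estimate, for which we admit $n=2$. Consider functions
\begin{equation}\label{H}
H(K,u)=c_0+\sum_{j=1}^{n-1}\int_{S^{n-1}}g_j(u\cdot v)\,dS_j(K,v)+c_nV_n(K)
\end{equation}
with real $c_0,c_n$ and \emph{polynomials} $g_j$. We call $H$ \emph{admissible} if $H(K,\cdot)$ is a support function for every $K\in\K$. Let $\|H\|$ be the supremum of $|H(K,u)|$ over $K\subseteq B$ and $u\in S^{n-1}$. Unless stated otherwise, $C$ denotes constants depending only on $n$. Since $H(\lambda K,u)$ is a polynomial in $\lambda\geq0$ of degree at most $n$, each summand in (\ref{H}) has norm at most $C\|H\|$.

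Testing the Laplacian on bodies of revolution is the idea behind Dorrek's estimate in degree one \ci{Dor}. We combine it with a reduction of the dimension, and with a choice of scale that controls the summands of higher degree.

\begin{prop}\label{apriori}
If $n\geq2$ and $H$ is admissible, then $\|N_{n-j}g_j\|_1\leq C\|H\|$ for $1\leq j\leq n-1$.
\end{prop}

\noindent{\it Proof.} We may assume $\|H\|\leq1$, and we use induction on $n$. For $n=2$ the first step below is void.

\vspace{0.1cm}
\emph{Step 1: the degrees $j\geq2$.} Let $\xi\perp\e$ be a unit vector and $I=[o,\xi]$. For $K\subseteq\xi^\perp$ and $\lambda\geq0$, the projection formula for mixed volumes gives
\[S_j(K+\lambda I,\cdot)=S_j(K,\cdot)+\frac{j\lambda}{n-1}\,S_{j-1}^{\xi^\perp}(K,\cdot),\]
where the last area measure is taken in $\xi^\perp$. For $u\in S^{n-1}\cap\xi^\perp$ we therefore have
\[H(K+\lambda I,u)=H(K,u)+\lambda\tilde H(K,u).\]
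Here $\tilde H$ is of the form (\ref{H}) in $\xi^\perp$, with data
\begin{equation}\label{reduce}
\tilde c_0=\frac1{n-1}\int_{S^{n-2}}\breve g_1\,dv,\qquad\tilde g_{j-1}=\frac j{n-1}\,g_j\quad(j\geq2),\qquad\tilde c_{n-1}=c_n.
\end{equation}
Letting $\lambda\to\infty$ shows that $\tilde H$ is admissible, and $\lambda=1$ shows that $\|\tilde H\|\leq C$. The induction hypothesis yields $\|N_{n-j}g_j\|_1\leq C$ for $j\geq2$.

\vspace{0.1cm}
\emph{Step 2: the degree $j=1$.} Define
\[P_j(\theta)=(T_{n-j-1}\mathcal D_{n-1}g_j)(\cos\theta),\qquad1\leq j\leq n-1.\]
The function $R$ which corresponds to $P_j$ in Lemma \ref{volterra} is
\[N_{n-j}g_j+(j-1)\frac{A_{n-j}g_j}{\sin\theta}.\]
Thus Step 1, (\ref{AN}), and (\ref{PR}) imply
\begin{equation}\label{Pj}
|P_j(\theta)|\leq|(N_{n-j}g_j)(\theta)|+\frac C{\sin\theta},\qquad j\geq2.
\end{equation}

Fix $0<\alpha<\frac\pi2<\beta<\pi$ and write $[F]=F(\alpha)/|\cos\alpha|+F(\beta)/|\cos\beta|$ for functions $F$ on $(0,\pi)$. Admissibility implies $\Box_nH(K,\cdot)\geq0$. We evaluate this at $\e$ for $K=\lambda Z_{\alpha,\beta}$. By Proposition \ref{disk} (i) and (iii), and since $V_n(Z_{\alpha,\beta})=\frac1n\kappa_{n-1}[\sin]$,
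\begin{equation}\label{cone}
\frac{(n-1)c_0}{\kappa_{n-1}}+\sum_{j=1}^{n-1}\lambda^j[P_j]+\frac{n-1}n\,c_n\lambda^n[\sin]\geq0.
\end{equation}
For $0<\lambda\leq1$ it follows that
\[[P_1]+\frac C\lambda+C[1]+\lambda\sum_{j\geq2}[\,|P_j|\,]\geq0.\]
Now choose $\lambda=\min\{\sin\alpha,\sin\beta\}^{1/2}$. Then $1/\lambda\leq[\sin^{-1/2}]$, and we arrive at $[P_1+F]\geq0$, where
\[F(\theta)=C\sin^{-1/2}\theta+\sin^{1/2}\theta\sum_{j\geq2}|P_j(\theta)|.\]
This function does not depend on $\alpha$ and $\beta$, and $\|F\|_1\leq C$ by (\ref{Pj}).

The inequality $[P_1+F]\geq0$ says that every value of $(P_1+F)/\cos$ on $(\frac\pi2,\pi)$ is at most every value on $(0,\frac\pi2)$. Hence there is $c\in\R$ with
\[P:=P_1-c\cos\theta\geq-F.\]
Apply Lemma \ref{volterra} with $k=n-2$ and $f=\mathcal D_{n-1}g_1-ct$. It relates $P$ to
\[R=N_{n-1}g_1-c\sin^{n-2}\theta\cos\theta.\]
We have $\int_0^\pi R=\kappa_{n-1}^{-1}\int_{S^{n-1}}\breve g_1\,dv$, and the last integral is the summand of degree one in $H(B,\e)$. Thus $|\int_0^\pi P|\leq C$ and
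\[\|R\|_1\leq2\|P\|_1\leq2\int_0^\pi P+4\|F\|_1\leq C.\]
By (\ref{AN}), $\int_0^\pi R\cos\theta\,d\theta=-c\int_0^\pi\sin^{n-2}\theta\cos^2\theta\,d\theta$. So $|c|\leq C$, and therefore $\|N_{n-1}g_1\|_1\leq C$. \qed

\noindent{\it Proof of Theorem \ref{main}.} Let $\Phi\in\MVal$. By Theorem \ref{known}, the Steiner point of $\Phi K$ is the origin, so $o\in\Phi K$. Also by Theorem \ref{known}, the mean width of $\Phi K$ has the form $\sum_j\alpha_jV_j(K)$. Large $j$-dimensional bodies show that $\alpha_j\geq0$. For $K\subseteq B$, the mean width of $\Phi K$ is therefore at most $2r(\Phi)$, and so $\Phi K\subseteq Cr(\Phi)B$.

The functions
\begin{equation}\label{Hl}
H_l(K,\cdot)=h(\Phi K,\cdot)\ast\breve\eta_l
\end{equation}
are of the form (\ref{H}) with $\breve g_j=\mu_j\ast\breve\eta_l$. They are admissible and satisfy $\|H_l\|\leq Cr(\Phi)$. By Lemma \ref{poly} and Proposition \ref{apriori}, the summand of degree $i$ in $H_l$ equals $\varphi_{i,\nu_{i,l}}$ with $\|\nu_{i,l}\|\leq Cr(\Phi)$. Along a subsequence, all $\nu_{i,l}$ converge weakly to centered measures $\nu_i$. Lemma \ref{basic} (i) gives
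\begin{equation}\label{nurep}
h(\Phi K,\cdot)=c_0+\sum_{i=1}^{n-1}\varphi_{i,\nu_i}(K,\cdot)+c_nV_n(K),\qquad\|\nu_i\|\leq Cr(\Phi).
\end{equation}
The summands are determined by their degrees, so the $\nu_i$ are unique by Lemma \ref{basic} (ii). Together with (\ref{split}) and Theorem \ref{convex}, this proves (ii).

The maps listed in (i) have the stated properties by Theorem \ref{convex} and standard properties of mixed volumes. Conversely, let $\Phi$ have these properties. Monotone translation invariant real valued valuations are continuous \ci{McM77}, and pointwise convergence of support functions is uniform. Hence $\Phi\in\MVal$, and (\ref{nurep}) holds. By a theorem of Bernig and Fu (Theorem 2.12 in \ci{BF}), the homogeneous components of a monotone, continuous, translation invariant real valued valuation are monotone. Thus each $\varphi_{i,\nu_i}(\cdot,\e)$ is monotone. By Lemma \ref{basic} (ii), $\nu_i\geq0$, so $\nu_i=\nu_{L_i}$ for a body of revolution $L_i$ which is unique up to translation. \qed

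\noindent{\it Proof of Theorem \ref{gen}.} Fix $i$ and let $m=n-i$. In this proof, constants may also depend on $g$ and $K$. If $g\in\mathcal G_m$, then $|\frac d{d\theta}g(\cos\theta)|\leq C\sin^{1-m}\theta$. So $g$ is continuous on $[-1,1]$ if $m=1$, while
\begin{equation}\label{growth}
|g(\cos\theta)|\leq C\sin^{3/2-m}\theta\qquad\mbox{if }m\geq2.
\end{equation}
In particular, $\breve g\in L^1(S^m)$. For every polynomial $\psi$, integration by parts gives
\[\int_{S^m}\breve g\,\Delta_S\breve\psi\,dv=-m\kappa_m\int_{-1}^1(1-t^2)^{m/2}g'(t)\psi'(t)\,dt.\]
The right side is bounded in absolute value by $C\max_{[-1,1]}|\psi|$. Hence $\Box_{m+1}\breve g$ is a zonal measure on $S^m$, and it is clearly centered.

Conversely, by a theorem of Berg \ci{Berg}, every centered zonal measure on $S^m$ equals $\Box_{m+1}\breve g$ for some $\breve g\in L^1(S^m)$, unique up to a linear function. Then $((1-t^2)^{m/2}g')'$ is a finite measure on $(-1,1)$, so $g\in\mathcal G_m$. Let $\nu(g)$ be the axial image of $\frac{2n}{\kappa_m}\Box_{m+1}\breve g$. We have shown that $g\mapsto\nu(g)$ is a bijection from $\mathcal G_m$, modulo linear functions, onto the centered measures on $[-1,1]$.

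We claim that for $g\in\mathcal G_m$ and all $K$ and $u$,
\begin{equation}\label{transl}
\int_{S^{n-1}}g(u\cdot v)\,dS_i(K,v)=\varphi_{i,\nu(g)}(K,u).
\end{equation}
For polynomials this is Lemma \ref{poly}. In general, let $g_l$ be the polynomials obtained by regularizing $\breve g$ on $S^m$. Then $\nu(g_l)\to\nu(g)$ weakly, with bounded total variations. Moreover, $\breve g_l\to\breve g$ in $L^1(S^m)$, and hence in $L^1(S^{n-1})$ because $m\leq n-1$. By Lemma \ref{basic} (i), (\ref{transl}) holds for almost every $u$.

It remains to see that the left side of (\ref{transl}) converges absolutely and is continuous in $u$. This is clear for $m=1$. For $m\geq2$ we use Firey's estimate \ci{Fir} that the $S_i(K,\cdot)$-measure of any cap of radius $r$ is at most $Cr^{m-1}$. By (\ref{growth}) and a dyadic decomposition, the integral of $|g(u\cdot v)|$ over the caps of radius $r$ about $\pm u$ is at most $Cr^{1/2}$, uniformly in $u$. Cutting $g$ off continuously near $\pm1$ thus exhibits the left side as a uniform limit of continuous functions. This proves (\ref{transl}).

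The representation (\ref{rep}) and its uniqueness now follow from (\ref{nurep}). Statement (i) follows from Theorem \ref{main} (i), and (ii) follows from (\ref{split}) and Theorem \ref{convex}. \qed

The following consequence extends Dorrek's Lipschitz estimate \ci{Dor} from $\MVal_1$ to $\MVal$. We write $d$ for the Hausdorff metric.

\begin{koro}
If $\Phi\in\MVal$ and $K,K'\subseteq RB$, then
\[d(\Phi K,\Phi K')\leq C\,r(\Phi)(1+R)^{n-1}d(K,K').\]
\end{koro}

\noindent{\it Proof.} With $\varepsilon=d(K,K')\leq2R$ we have $K\subseteq K'+\varepsilon B$ and $K'\subseteq K+\varepsilon B$. Apply the monotonicity and multilinearity of mixed volumes to each term in Theorem \ref{main} (ii), noting that $c_n\leq Cr(\Phi)$. \qed

\noindent{\bf Examples:}
\begin{enumerate}
\item[(a)] If $L=[-\e,\e]$, then $\Psi_{i,L}$ is a multiple of the projection body map of order $i$. If $L=D$, it is a multiple of the even part of a mean section operator of Goodey and Weil \ci{GW} (see \ci{BHO,BOS}). The corresponding measures $\nu_L$ are multiples of $\delta_0$ and of $\delta_{-1}+\delta_1$.

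\item[(b)] For $1\leq i\leq n-2$ there are smooth even elements of $\MVal_i$ which are not monotone, so differences are needed even in the setting of \ci{SW15}. We follow the idea of Dorrek's example for $i=1$ \ci{Dor}. Take a smooth $\chi$ supported in $[-1,1]$ with $\chi(0)=0$ and $\chi'(0)=-1$, and let
\[g(t)=1+\delta\,\chi\big((1-t^2)/\delta\big).\]
Expression (\ref{hess}) equals $1$ where $1-t^2\geq\delta$, and it is bounded uniformly in small $\delta>0$. The function $f(t)=\max\{2-(1-t^2)/\delta,0\}$ satisfies $|T_{n-i-1}f|\leq C\delta^{1/2}$. Since $D\subseteq B$, Proposition \ref{disk} (i) gives
\[S_i(K,\{v:1-(u\cdot v)^2\leq\delta\})\leq C\delta^{1/2}S_i(K,S^{n-1}).\]
For small $\delta$, the integral of (\ref{hess}) against $S_i(K,\cdot)$ is thus non-negative for all $K,u,w$, and $g$ generates an element of $\MVal_i$. It is not monotone by Theorem \ref{gen} (i), because $(\mathcal D_{n-i}g)(1)=-(n-i)$.
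\end{enumerate}

In degree $n-1$, Minkowski's existence theorem leads to a description of the whole cone. For even $g$ one can take $c=0$ below, which is the condition found in \ci{Schu07}.

\begin{prop}\label{top}
A function $g\in C([-1,1])$ generates an element of $\MVal_{n-1}$ if and only if there is $c\in\R$ such that
\begin{equation}\label{topineq}
\nabla_S^2\breve g+\breve g\,\mathrm{Id}\geq c\,(\e\cdot u)\,\mathrm{Id}
\end{equation}
in the sense of distributions on $S^{n-1}$.
\end{prop}

\noindent{\it Proof.} If (\ref{topineq}) holds, then it holds with any pole $v$ in place of $\e$. Integration against the centered measure $S_{n-1}(K,\cdot)$ makes the right side vanish. So $S_{n-1}(K,\cdot)\ast\breve g$ is a support function.

For the converse, first let $g$ be a polynomial. Fix orthonormal $u,w$ and denote (\ref{hess}) by $F(v)$. The integral of $F$ against every surface area measure is non-negative. By Minkowski's theorem, these measures are weakly dense among the centered non-negative measures. Let $u\cdot v_+>0>u\cdot v_-$, and place the mass $1/|u\cdot v_\pm|$ at $v_\pm$ and at $2(u\cdot v_\pm)u-v_\pm$. This measure is centered, so
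\[\frac{F(v_+)}{|u\cdot v_+|}+\frac{F(v_-)}{|u\cdot v_-|}\geq0.\]
Hence $F(v)\geq c\,u\cdot v$ for some $c$ and all $v$. By rotation invariance, the same $c$ serves for all $u,w$, and taking $v=\e$ gives (\ref{topineq}). Integrating the trace of (\ref{topineq}) against $1\pm\e\cdot u$ shows that $\kappa_n|c|\leq\int\breve g\,du$. For general $g$ we may therefore regularize and pass to a subsequence along which the constants converge. \qed

\heading{Klain bodies and the Alesker--Fourier transform}

We first recall some facts from \ci{Schu10,SW15}. Fix an $i$-dimensional subspace $E$ and a convex body $K_E\subseteq E$ with $V_i(K_E)=1$. The \emph{Klain body} $M=\Phi K_E$ of an even $\Phi\in\MVal_i$ is $\mathrm O(i)\times\mathrm O(n-i)$ invariant and determines $\Phi$. We can thus write $h(M,x)=\rho(p,q)$, where $p$ and $q$ are the lengths of the projections of $x$ to $E$ and $E^\perp$. We call $\rho$ the \emph{profile} of $\Phi$, and denote by $\mathcal P_i$ the cone of all profiles of even elements of $\MVal_i$.

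If $\Phi$ has a spherical Crofton measure, then the cosine transform of this measure is a positive multiple of $h_M$. One calls $\Phi$ \emph{smooth} if $K\mapsto h(\Phi K,\e)$ is a smooth valuation in the sense of Alesker. This is the case when $\Phi$ has a polynomial generating function. The Alesker--Fourier transform composes Klain functions with the orthogonal complement map. Hence the transform of a smooth even $\Phi\in\MVal_i$ lies in $\MVal_{n-i}$ exactly when $(p,q)\mapsto\rho(q,p)$ belongs to $\mathcal P_{n-i}$.

By (\ref{nurep}), each $\Phi\in\MVal_i$ satisfies $h(\Phi K,\cdot)=\varphi_{i,\nu}(K,\cdot)$ for a unique centered $\nu$. Replacing $K$ by $-K$ reflects $\nu$, so $\Phi$ is even if and only if $\nu$ is.

\begin{lem}\label{klain}
Let $\Phi\in\MVal_i$ be even, with measure $\nu$ and profile $\rho$, and let $m=n-i$.
\begin{enumerate}
\item[(i)] There is a constant $c_{n,i}>0$ such that
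\[\rho(p,q)=c_{n,i}\int_{[-1,1]}\int_{S^{m-1}}\max\big\{p|t|,\,q\sqrt{1-t^2}\,|\omega_1|\big\}\,d\omega\,d\nu(t),\]
and $\nu$ is the only even measure with this property.
\item[(ii)] On $(-1,1)$ we have $\displaystyle\nu\geq-C\|\nu\|\frac{|t|}{1-t^2}\,dt$.
\end{enumerate}
Moreover, $\mathcal P_i$ is closed under pointwise convergence.
\end{lem}

\noindent{\it Proof.} Write $u=p\xi+q\xi'\in S^{n-1}$ with unit vectors $\xi\in E$ and $\xi'\in E^\perp$, and let $F=E^\perp\oplus\R\xi$. Two applications of the projection formula for mixed volumes (Theorem 5.3.1 in \ci{Sch14}) give
\[V(K_E[i],L(u),D(u)[m-1])=\frac{m+1}{\binom ni}\,V^F\big([o,\xi],L(u)|F,(D(u)|F)[m-1]\big).\]
Since $u\in F$, the projection $L(u)|F$ is a body of revolution in $F$ with the same meridian as $L$. Consider the measure on the unit sphere of $F$ which is zonal about $u$ and has axial image $\nu$. By Proposition \ref{disk} (ii), applied in $F$, the value $\rho(p,q)$ is a fixed positive multiple of the cosine transform of this measure at $\xi$, that is, of
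\[\int_{[-1,1]}\int_{S^{m-1}}\big|pt+q\sqrt{1-t^2}\,\omega_1\big|\,d\omega\,d\nu(t).\]
Averaging over $\pm\omega$ gives the formula in (i). Uniqueness follows from the injectivity of the cosine transform on even measures.

For (ii), consider the regularizations (\ref{Hl}). They are generated by even polynomials $g_l$ in degree $i$ alone. Applying (\ref{reduce}) $i-1$ times shows that $S_1(K,\cdot)\ast\breve g_l$ is admissible in $\R^{m+1}$. Inequality (\ref{cone}) with $\beta=\pi-\alpha$ then gives $T_{m-1}\mathcal D_mg_l\geq0$. By (\ref{PR}),
\[N_mg_l\geq-(m-1)\,|\cot\theta|\,\|N_mg_l\|_1.\]
This says that $\nu_{i,l}\geq-(m-1)\|\nu_{i,l}\|\,|t|(1-t^2)^{-1}dt$. Since $\|\nu_{i,l}\|\leq Cr(\Phi)\leq C\|\nu\|$, we obtain (ii) in the limit.

Finally, suppose that the profiles of even $\Phi_l\in\MVal_i$ converge. The mean width of $\Phi_lK$ is $V_i(K)$ times the mean width of the Klain body of $\Phi_l$. Hence $r(\Phi_l)$ is bounded. By (\ref{nurep}), a subsequence of the corresponding measures converges weakly. By Lemma \ref{basic} (i), the limit measure defines an even element of $\MVal_i$ with the limit profile. \qed

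Both questions from \ci{SW15} are decided by the behavior of $\mathcal P_i$ under scaling of one variable.

\begin{prop}\label{scale}
Let $1\leq i\leq n-2$. Suppose that $(p,q)\mapsto\rho(\lambda p,q)$ belongs to $\mathcal P_i$ for all $\lambda\in(0,1]$, and that $\rho(\cdot,1)$ is constant on $[0,1]$. Then $\rho(1,0)=0$.
\end{prop}

\noindent{\it Proof.} Let $\nu$ be the even measure belonging to $\rho$, and put $w_\lambda(t)=(\lambda^2t^2+1-t^2)^{1/2}$. By Lemma \ref{klain} (i), the measure belonging to $\rho(\lambda p,q)$ is the image of $w_\lambda\nu$ under the homeomorphism $t\mapsto\lambda t/w_\lambda(t)$ of $[-1,1]$. Its total variation is at most $\|\nu\|$.

A Borel set $Y\subseteq[-a,a]$, where $a<1$, is mapped into an interval about $0$ of length $O(\lambda)$. So Lemma \ref{klain} (ii) yields
\[\int_Yw_\lambda\,d\nu\geq-O(\lambda^2).\]
Letting $\lambda\to0$, we find that $\nu\geq0$ on $(-1,1)$.

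For $0<p\leq1$, the equality $\rho(p,1)=\rho(0,1)$ means that
\[\int_{[-1,1]}\int_{S^{n-i-1}}\max\Big\{|t|-\frac{\sqrt{1-t^2}\,|\omega_1|}p,\,0\Big\}\,d\omega\,d\nu(t)=0.\]
Letting $p\to0$ shows that the even measure $\nu$ has no mass at $\pm1$. Thus $\nu\geq0$. Since $n-i\geq2$, the inner integral is positive for every $t\neq0$. Hence $\nu$ is concentrated at $0$, and $\rho(1,0)=0$. \qed

\noindent{\it Proof of Theorem \ref{even}.} Let $i\leq n-2$. By Proposition \ref{scale}, there is $\lambda>0$ such that $\max\{\lambda p,q\}\notin\mathcal P_i$. This function describes the support function of the convex hull $M$ of $\lambda B\cap E$ and $B\cap E^\perp$. As $\mathcal P_i$ is a closed cone, for large $l$ no positive multiple of the support function $h_M\ast\breve\eta_l$ belongs to a Klain body. This support function is an even $\mathrm O(i)\times\mathrm O(n-i)$ invariant polynomial on the sphere. It is therefore the cosine transform of an invariant measure with polynomial density, and this measure proves (i).

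Now let $2\leq i\leq n-1$ and define
\[\rho(p,q)=\int_{S^{n-i-1}}\max\{p|\omega_1|,\,q\}\,d\omega.\]
Then $\rho(\cdot,1)$ is constant on $[0,1]$ and $\rho(1,0)>0$. Proposition \ref{scale}, applied in degree $n-i$, provides $\lambda>0$ such that $(p,q)\mapsto\rho(\lambda p,q)$ is not in $\mathcal P_{n-i}$.

On the other hand, let $t=(1+\lambda^2)^{-1/2}$, and let $L$ be a double cone for which $\nu_L$ is a suitable positive multiple of $\delta_t+\delta_{-t}$. By Lemma \ref{klain} (i), the profile of $\Psi_{i,L}$ is $(p,q)\mapsto\rho(\lambda q,p)$. The regularizations (\ref{Hl}) of $\Psi_{i,L}$ are smooth even elements of $\MVal_i$, and their profiles converge to this function. Since $\mathcal P_{n-i}$ is closed, their Alesker--Fourier transforms are not Minkowski valuations for large $l$.

Finally, let $i=1$ and $E=\R\e$. The Klain body $M$ of an even $\Phi\in\MVal_1$ with profile $\rho$ is an origin-symmetric body of revolution. Hence $\frac12S_{n-1}(K,\cdot)\ast h_M$ defines an even element of $\MVal_{n-1}$, and its profile is $(p,q)\mapsto\rho(q,p)$. This completes the proof of (ii). \qed

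\begin{small}
\begin{thebibliography}{99}

\bibitem{Berg} C. Berg, \emph{Corps convexes et potentiels sph\'eriques}, Mat.-Fys. Medd. Danske Vid. Selsk. {\bf 37} (1969), no. 6.

\bibitem{BF} A. Bernig and J.H.G. Fu, \emph{Hermitian integral geometry}, Ann. of Math. {\bf 173} (2011), 907--945.

\bibitem{BHO} L. Brauner, G.C. Hofst\"atter, and O. Ortega-Moreno, \emph{The Klain approach to zonal valuations}, arXiv:2410.18651.

\bibitem{BO} L. Brauner and O. Ortega-Moreno, \emph{Fixed points of mean section operators}, arXiv:2302.11973.

\bibitem{BOS} L. Brauner, O. Ortega-Moreno, and F.E. Schuster, \emph{Radon transforms of projection functions and Aleksandrov--Fenchel inequalities}, arXiv:2610.18268.

\bibitem{Dor} F. Dorrek, \emph{Minkowski endomorphisms}, Geom. Funct. Anal. {\bf 27} (2017), 466--488.

\bibitem{Fir} W.J. Firey, \emph{Local behaviour of area functions of convex bodies}, Pacific J. Math. {\bf 35} (1970), 345--357.

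\bibitem{GW} P. Goodey and W. Weil, \emph{The determination of convex bodies from the mean of random sections}, Math. Proc. Cambridge Philos. Soc. {\bf 112} (1992), 419--430.

\bibitem{HMU} D. Hug, F. Mussnig, and J. Ulivelli, \emph{Kubota-type formulas and supports of mixed measures}, arXiv preprint, 2024.

\bibitem{Kid} M. Kiderlen, \emph{Blaschke- and Minkowski-endomorphisms of convex bodies}, Trans. Amer. Math. Soc. {\bf 358} (2006), 5539--5564.

\bibitem{Kno} J. Knoerr, \emph{Zonal valuations on convex bodies}, arXiv:2409.01897.

\bibitem{Lud02} M. Ludwig, \emph{Projection bodies and valuations}, Adv. Math. {\bf 172} (2002), 158--168.

\bibitem{Lud05} M. Ludwig, \emph{Minkowski valuations}, Trans. Amer. Math. Soc. {\bf 357} (2005), 4191--4213.

\bibitem{McM77} P. McMullen, \emph{Valuations and Euler-type relations on certain classes of convex polytopes}, Proc. London Math. Soc. {\bf 35} (1977), 113--135.

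\bibitem{McM90} P. McMullen, \emph{Monotone translation invariant valuations on convex bodies}, Arch. Math. {\bf 55} (1990), 595--598.

\bibitem{Sch74} R. Schneider, \emph{Equivariant endomorphisms of the space of convex bodies}, Trans. Amer. Math. Soc. {\bf 194} (1974), 53--78.

\bibitem{Sch14} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, Cambridge, 2014.

\bibitem{Schu07} F.E. Schuster, \emph{Convolutions and multiplier transformations of convex bodies}, Trans. Amer. Math. Soc. {\bf 359} (2007), 5567--5591.

\bibitem{Schu10} F.E. Schuster, \emph{Crofton measures and Minkowski valuations}, Duke Math. J. {\bf 154} (2010), 1--30.

\bibitem{SW15} F.E. Schuster and T. Wannerer, \emph{Even Minkowski valuations}, Amer. J. Math. {\bf 137} (2015), 1651--1683.

\bibitem{SW18} F.E. Schuster and T. Wannerer, \emph{Minkowski valuations and generalized valuations}, J. Eur. Math. Soc. {\bf 20} (2018), 1851--1884.

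\end{thebibliography}
\end{small}

\end{document}
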